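\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Bk}{\Bbbk}
\newcommand{\Br}{\mathbf r}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\GL}{GL}
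\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pLog}{Log}

\title[Integral cohomology of character varieties]{Integral cohomology of character varieties, Macdonald polynomials and Koszul complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral intersection cohomology of a generic $\GL_n$-character variety of a punctured Riemann surface is free, for local monodromies of arbitrary Jordan type. Thus Mellit's formula for the Poincar\'e polynomial and its extension by Ballandras hold over $\BZ$. More generally, over any field we compute the cohomology with coefficients in any perverse sheaf on the nilpotent cone that has a Weyl filtration. The decomposition theorem is replaced by the exactness of Koszul complexes built from smooth moduli spaces. We also compute the integral equivariant cohomology of the representation variety for arbitrary eigenvalues, when the conjugacy classes are semisimple or regular and one of them has simple spectrum.
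\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The problem}
Consider a compact Riemann surface $\Sigma$ of genus $g$, punctured at the points of a nonempty set $S=\{s_1,\ldots,s_k\}$. Conjugacy classes $C_1,\ldots,C_k\subset\GL_n=\GL_n(\BC)$ define the representation variety
\[
\CR=\Big\{(A_\bullet,B_\bullet,M_\bullet)\in\GL_n^{2g}\times\overline C_1\times\cdots\times\overline C_k:\ \prod_{l=1}^g[A_l,B_l]\,M_1\cdots M_k=1\Big\}
\]
and the character variety $\CM=\CR\git\GL_n$. When the eigenvalues are generic (Definition \ref{defn:generic}), $\CM$ is empty or has dimension
\[
D=(2g-2)n^2+2+\sum_i\dim C_i.
\]
It is then smooth if the classes are semisimple, and singular in general.

For generic semisimple classes Mellit \cite{Me} proved the formula for the Poincar\'e polynomial predicted by Hausel, Letellier and Rodriguez-Villegas \cite{HLV}. Ballandras \cite{Ba} extended it to the intersection cohomology for all generic classes, as conjectured by Letellier \cite{Le}. These theorems, like the recent $P=W$ theorem of Su \cite{Su} for the same varieties, have coefficients of characteristic zero.

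Over $\BZ$, the smooth case of a single central monodromy has been studied. Markman \cite{Mar} found generators of the cohomology ring, and the absence of torsion goes back to Groechenig and Shen \cite{GS}; see \cite{SZ} for an application. We know of no earlier result on the integral intersection cohomology for non-semisimple classes. Its local counterpart is the Mirkovi\'c--Vilonen conjecture on stalks, proved by Achar and Rider \cite{AR}.

For non-generic eigenvalues, Scognamiglio \cite{Sc} studied the compactly supported cohomology of $[\CR/\GL_n]$. As this stack is singular, its ordinary cohomology $H^*_{\GL_n}(\CR)$ is a different invariant. Daskalopoulos, Weitsman, Wentworth and Wilkin \cite{DWWW} computed it rationally for closed surfaces in rank $2$.

\subsection{Integer coefficients}
Our main result is Theorem \ref{thm:main}. It says that \emph{for every generic tuple of conjugacy classes the group $IH^*(\CM,\BZ)$ is free}, and
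\[
\sum_i\rank IH^i(\CM,\BZ)\,u^i=u^D\big(\BH_n(-1,u^{-1}),\,s_{\lambda'}\big).
\]
Here $IH^*$ is the intersection cohomology of Goresky and MacPherson for the middle perversity, $\BH_n$ is the kernel of \cite{HLV} built from modified Macdonald polynomials, and $s_{\lambda'}$ is the product of Schur functions attached to the Jordan types. In particular Mellit's formula holds with coefficients in every field (Corollary \ref{cor:ordinary}).

We deduce this from Theorem \ref{thm:sheaves}, in which the coefficients are any modular perverse sheaf with a Weyl filtration and $s_{\lambda'}$ is replaced by its character. Freeness fails if one uses compact supports, replaces $\overline C_i$ by $C_i$, or drops genericity (Remark \ref{rem:sharp}).

For equivariant cohomology genericity can be dropped. Theorem \ref{thm:nongeneric} shows that $H^*_{\GL_n}(\CR,\BZ)$ is free and gives its Poincar\'e series for all eigenvalues, provided that $C_1$ has simple spectrum and every eigenvalue of every class is either semisimple or has a single Jordan block.

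\subsection{Plan of the paper}
Section \ref{sec:sym} recalls the kernel $\BH_n$ and the dictionary between perverse sheaves on the nilpotent cone and polynomial representations. Section \ref{sec:koszul} constructs the Koszul complexes, and Section \ref{sec:semi} proves their exactness on semiprojective varieties. These two sections contain the central argument and do not involve curves. Section \ref{sec:moduli} verifies the hypotheses for moduli spaces of parabolic $\hbar$-connections. The theorems are proved in Section \ref{sec:final}.

\subsection{Main ideas}
The singularities of a generic $\CM$ are those of nilpotent orbit closures. In characteristic zero the intersection complex is a direct summand of the direct image from a resolution, and this is how Ballandras reduces to the smooth case. In characteristic $p\le n$ such a splitting need not exist, so freeness for the resolution is not enough.

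We use a larger supply of smooth moduli spaces. Give a Higgs bundle flags preserved by its residues, and on each graded piece either require the residue to vanish or leave it free. The first choice corresponds to an exterior power $\bigwedge^m$ and the second to a divided power $\Gamma^m$. The two are linked by a Koszul complex
\[
0\to\Gamma^m\to{\textstyle\bigwedge^1}\otimes\Gamma^{m-1}\to\cdots\to{\textstyle\bigwedge^m}\to0.
\]
The key point is that this complex stays exact in each degree of global cohomology. Indeed, on each Bia\l ynicki-Birula cell of the global nilpotent cone the residue kills a nonzero subbundle, and such a subbundle splits the complex. Divided powers are projective, and Weyl modules have right resolutions by summands of sums of products of exterior powers. Homological algebra then gives exactness on all modules with a Weyl filtration.

Freeness for the smooth spaces comes from a decomposition of the diagonal. That method is due to Ellingsrud and Str\o mme \cite{ES} and Beauville \cite{Be}, and over $\BZ$ to Markman \cite{Mar}. We apply it to fixed loci, as Nakajima did for quiver varieties \cite[\S7]{Na}. The only enumerative input is Mellit's theorem.

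\subsection{What is not proved}
We do not determine the cohomology of the simple perverse sheaves in small characteristic. In the non-generic case our method does not reach tuples in which every class has a repeated eigenvalue.

\section{Symmetric functions and perverse sheaves}\label{sec:sym}

\subsection{Types and the kernel}
A \emph{type} of rank $n=|\Br|$ is a finite collection $\Br=(r_{i,j})$ of nonnegative integers, $1\le i\le k$, with $\sum_jr_{i,j}=n$ for every $i$. Types are compared entrywise. Put
\[
d_\Br=(2g-2+k)n^2-\sum_{i,j}r_{i,j}^2+2.
\]
Let $v_{i,j}$ be the distinct eigenvalues of $C_i$, let $r_{i,j}$ be their multiplicities, and let the partition $\lambda^{i,j}$ of $r_{i,j}$ list the sizes of the Jordan blocks. Write $\lambda=(\lambda^{i,j})$ and $v^{\Br'}=\prod v_{i,j}^{r'_{i,j}}$.

\begin{defn}\label{defn:generic}
The classes are \emph{generic} if $v^\Br=1$ and $v^{\Br'}\ne1$ for all types $\Br'\le\Br$ with $0<|\Br'|<n$.
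\end{defn}

In alphabets $X_1,\ldots,X_k$ put $h_\Br=\prod h_{r_{i,j}}[X_i]$ and $s_{\lambda'}=\prod s_{(\lambda^{i,j})'}[X_i]$, where the prime denotes the conjugate partition. Let $\BH_n(z,w)$ be the part of degree $n$ in each alphabet of
\[
(z^2-1)(1-w^2)\pLog\sum_\nu\prod_{\square\in\nu}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\prod_{i=1}^k\tilde H_\nu[X_i;z^2,w^2].
\]
Here $\pLog$ is the plethystic logarithm, $\nu$ runs over partitions, $a$ and $l$ are the arm and leg of $\square$, and $\tilde H_\nu$ is the modified Macdonald polynomial. The coefficients of $\BH_n$ are polynomials in $z,w$ by \cite{Me2}. For $f$ of degree $n$ in each alphabet we use the Hall pairing to define
\[
P(f)=\big(\BH_n(-1,u^{-1}),\,f\big).
\]

\subsection{Perverse sheaves on the nilpotent cone}
Fix a field $\Bk$. Cohomology has coefficients in $\Bk$ unless stated otherwise, and direct images are derived. Let $L=\prod_{i,j}\GL_{r_{i,j}}$, with Lie algebra $\fl$ and nilpotent cone $\CN$. Let $\Perv$ be the category of $L$-equivariant perverse $\Bk$-sheaves on $\CN$. The orbit $\iota:O_\lambda\to\CN$ of Jordan type $\lambda$ defines the standard object
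\[
\Delta_\lambda={}^pH^0\big(\iota_!\Bk[\dim O_\lambda]\big).
\]
An object is \emph{$\Delta$-filtered} if it is an iterated extension of standard objects.

\begin{defn}
A \emph{pattern} $R$ is a splitting of each $r_{i,j}$ into an ordered sum of positive integers, called blocks, each of which is marked \emph{zero} or \emph{free}. A zero pattern has only zero blocks, and a free pattern has only free blocks.
\end{defn}

Let $Q_R\subset L$ be the group of block upper triangular matrices. Let $\fq_R$ be the subspace of its Lie algebra on which the diagonal blocks marked zero vanish. Put
\[
\pi_R:\CN_R=L\times^{Q_R}(\fq_R\cap\CN)\to\CN,\qquad\CS_R=\pi_{R*}\Bk[\dim\CN_R].
\]
With $m$ running over the sizes of blocks, we have
\begin{equation}\label{eq:dim}
\dim\CN_R=\dim L-\sum_{\text{zero}}m^2-\sum_{\text{free}}m.
\end{equation}

\begin{prop}[Mirkovi\'c--Vilonen \cite{MV}, Mautner \cite{Mau}]\label{prop:satake}
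Let $W_{i,j}=\Bk^{r_{i,j}}$. The category $\Perv$ is equivalent to the category of polynomial representations of $\prod\GL(W_{i,j})$ of multidegree $\Br$. Moreover:
\begin{enumerate}
\item $\Delta_\lambda$ corresponds to the Weyl module of highest weight $\lambda$, and $\Delta_\lambda=\IC(\overline O_\lambda,\BZ)\otimes^{\mathbf L}_\BZ\Bk$;
\item $\CS_R$ corresponds to the tensor product with a factor $\bigwedge^mW_{i,j}$ for each zero block of size $m$ in $r_{i,j}$, and a factor $\Gamma^mW_{i,j}$ for each free one.
\end{enumerate}
\end{prop}
\begin{proof}
We recall the argument for one factor $\GL_r$; it is the same for a product. Let $\Gr$ be the variety of submodules $M\subset\BC[[x]]^r$ of colength $r$. The geometric Satake equivalence identifies equivariant perverse sheaves on $\Gr$ with polynomial representations of degree $r$. Standard sheaves correspond to Weyl modules, commute with change of scalars, and over $\BZ$ coincide with intersection complexes \cite[\S\S8, 13]{MV}.

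The map $\Gr\to[\CN/\GL_r]$ sending $M$ to $(\BC[[x]]^r/M,x)$ is smooth and surjective with connected fibers, and it matches the orbits. So the shifted pullback embeds $\Perv$ as a full subcategory closed under subquotients \cite[\S4.2]{BBD}, and (1) follows.

The base change of $\pi_R$ is the convolution map for Schubert varieties of weights $(1^m)$ and $(m)$. The former are smooth. The latter are smoothly equivalent to the nilpotent cone of $\GL_m$, so they are local complete intersections and their shifted constant sheaves are perverse over $\BZ$. Such a constant sheaf has no quotient supported on the boundary, so it is a quotient of the standard sheaf. The standard sheaf is the intersection complex, so the kernel is zero. This proves (2). Finally, the products of divided powers generate the category of polynomial representations, so the embedding is an equivalence.
\end{proof}

We use the following facts about polynomial representations \cite{Do}. There are enough projectives. Every $\CS_R$ is $\Delta$-filtered, and it is projective when $R$ is free. The \emph{tilting} objects are the direct summands of sums of $\CS_R$ for zero patterns $R$. Every $\Delta$-filtered $\CP$ has a finite resolution
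\begin{equation}\label{eq:tilt}
0\to\CP\to\CT^0\to\cdots\to\CT^l\to0
\end{equation}
by tilting objects.

Define a linear map $\ch$ on $K_0(\Perv)$ by $\ch\Delta_\lambda=s_{\lambda'}$. Then $\ch\CS_R$ is the product of $h_m[X_i]$ over the zero blocks and $e_m[X_i]$ over the free blocks. The $\CS_R$ for zero patterns span $K_0(\Perv)$.

\section{Koszul complexes}\label{sec:koszul}

\subsection{Subspaces of a kernel}
Let $V$ be a vector bundle of rank $m\ge1$ on a variety $X$, with an endomorphism $y$. Let $K_a=K_a(X)$ be the variety of pairs $(x,W)$, where $W\subset\ker y_x$ has dimension $a$. Let $K_{a,a+1}$ parametrize nested pairs $W\subset W'$ of such subspaces. The projection $p:K_{a,a+1}\to K_a$ is proper, and $p':K_{a,a+1}\to K_{a+1}$ is a $\BP^a$-bundle. Put
\[
\partial=p'_*p^*:H_c^*(K_a)\to H_c^{*-2a}(K_{a+1}).
\]
The same formula defines a morphism between the direct images on $X$ of the constant sheaves, and it commutes with base change in $X$. The composite $\partial^2$ involves pulling back to the $\BP^1$-bundle $K_{a,a+1,a+2}\to K_{a,a+2}$ and then integrating along it. So $\partial^2=0$, and we have a complex
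\begin{equation}\label{eq:koszul}
0\to H_c^*(K_0)\to H_c^*(K_1)\to\cdots\to H_c^*(K_m)\to0.
\end{equation}

\begin{lem}\label{lem:split}
If $y$ kills a subbundle $V'\subset V$ of positive rank, then \eqref{eq:koszul} is exact.
\end{lem}
\begin{proof}
Replacing $X$ by $\BP(V')$ replaces the complex by a direct sum of shifted copies of it. So we may assume that $y$ kills a line subbundle $\ell$. Let $K_a^\ell\subset K_a$ be the closed subset where $\ell\subset W$, and let $K_a^\circ$ be its complement. The sets $K_0^\ell$ and $K_m^\circ$ are empty.

If $W\in K_a^\circ$, $W'\in K_{a+1}^\ell$ and $W\subset W'$, then $W'=W+\ell$. Therefore the composite
\begin{equation}\label{eq:composite}
H_c^*(K_a^\circ)\to H_c^*(K_a)\xrightarrow{\partial}H_c^{*-2a}(K_{a+1})\to H_c^{*-2a}(K_{a+1}^\ell)
\end{equation}
is integration along the map $W\mapsto W+\ell$. This map is an $\BA^a$-bundle, so \eqref{eq:composite} is an isomorphism.

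Let $c\in H_c^*(K_a)$ be a cycle. By surjectivity of \eqref{eq:composite} for $a-1$, we can subtract a boundary so that $c$ vanishes on $K_a^\ell$. Then $c$ comes from $H_c^*(K_a^\circ)$, and injectivity of \eqref{eq:composite} gives $c=0$.
\end{proof}

\subsection{The complex of perverse sheaves}
Let $R$ be a pattern with a chosen free block of size $m$. For $0\le a\le m$ let $R_a$ be obtained by splitting this block into a zero block of size $a$ followed by a free block of size $m-a$, omitting empty blocks. The chosen block defines a bundle with an endomorphism on $\CN_R$, and $K_a(\CN_R)=\CN_{R_a}$. By \eqref{eq:dim} we have $\dim\CN_{R_{a+1}}=\dim\CN_{R_a}-2a$. So $\partial$ gives a complex in $\Perv$:
\begin{equation}\label{eq:sheafkoszul}
0\to\CS_{R_0}\to\CS_{R_1}\to\cdots\to\CS_{R_m}\to0.
\end{equation}

\begin{lem}\label{lem:sheafexact}
The complex \eqref{eq:sheafkoszul} is exact.
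\end{lem}
\begin{proof}
Suppose first that $L=\GL_m$ and $R$ has one block. The realization of the complex in the derived category \cite[\S3.1]{BBD} has the cohomology of the complex as its perverse cohomology. Its stalk at a point is computed by a spectral sequence whose first page is \eqref{eq:koszul} for that point. A nilpotent matrix has a nonzero kernel, so all stalks vanish by Lemma \ref{lem:split}.

The general complex is obtained from this one by exterior product with the sheaves of the other blocks, followed by parabolic induction. These operations are exact; in terms of Proposition \ref{prop:satake} they amount to tensoring with a fixed representation.
\end{proof}

\subsection{A criterion for exactness}

\begin{prop}\label{prop:criterion}
Let $\Phi^j$, $j\in\BZ$, be additive functors from $\Perv$ to vector spaces which turn short exact sequences into long exact cohomology sequences. Suppose that each $\Phi^j$ sends all the complexes \eqref{eq:sheafkoszul} to exact complexes. Then each $\Phi^j$ is exact on short exact sequences of $\Delta$-filtered objects.
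\end{prop}
\begin{proof}
Define $L_b\Phi^j$ by applying $\Phi^j$ to projective resolutions and taking homology. These functors have the usual long exact sequences. Call $\CP$ \emph{good} if, for all $j$, the natural map $L_0\Phi^j(\CP)\to\Phi^j(\CP)$ is bijective and $L_b\Phi^j(\CP)=0$ for $b>0$. It suffices to show that $\Delta$-filtered objects are good.

We first show that every $\CS_R$ is good, by induction on the total size of the zero blocks. If there are none, $\CS_R$ is projective. Otherwise we mark one zero block as free, which exhibits the given sheaf as the last term of a complex \eqref{eq:sheafkoszul}. The other terms are good by induction, and they form a resolution of the last term by Lemma \ref{lem:sheafexact}. So they compute its derived functors. The hypothesis now says that the last term is good. In particular all tilting objects are good.

Next let $0\to\CP\to\CT\to\CP'\to0$ be exact, with $\CT$ and $\CP'$ good. Then $L_b\Phi^j(\CP)=0$ for $b>0$, and
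\[
0\to L_0\Phi^j(\CP)\to\Phi^j(\CT)\to\Phi^j(\CP')\to0
\]
is exact for every $j$. Surjectivity in degree $j-1$ shows that $\Phi^j(\CP)$ is the same kernel. So $\CP$ is good. Induction on the length of \eqref{eq:tilt} completes the proof.
\end{proof}

\section{Semiprojective varieties}\label{sec:semi}

\subsection{Cells}
A smooth quasi-projective variety $X$ with a $\BC^*$-action is \emph{semiprojective} if its fixed locus is projective and $\lim_{t\to0}tx$ exists for all $x$. A function has weight $w$ if $f(tx)=t^wf(x)$, and likewise for sections of equivariant bundles.

We recall some facts from \cite{BB} and \cite[\S1]{HV}. For a component $F$ of the fixed locus, let $X_F^+$ and $X_F^-$ be the sets of points that tend to $F$ as $t\to0$ and $t\to\infty$ respectively. Both are affine space bundles over $F$. The \emph{core} $X^c=\bigcup X_F^-$ is projective, and
\begin{equation}\label{eq:core}
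H^*(X,\BZ)\xrightarrow{\ \sim\ }H^*(X^c,\BZ).
\end{equation}
The components can be ordered so that initial unions of the $X_F^+$ are open and initial unions of the $X_F^-$ are closed. Each $F$ is covered by invariant affine open sets $\Spec A\subset X$ that meet no other fixed component. Over $F\cap\Spec A$, the cells $X_F^+$ and $X_F^-$ are the spectra of $A/(A_{<0})$ and $A/(A_{>0})$.

\begin{lem}\label{lem:pure}
Suppose that the fixed locus of $X$ has torsion-free integral cohomology. Let $Z\subset X^c$ be a locally closed union of cells $X_F^-$, and $Z'\subset Z$ a closed union of cells. Then $H_c^*(Z,\BZ)$ is torsion-free, and
\[
0\to H_c^*(Z\setminus Z')\to H_c^*(Z)\to H_c^*(Z')\to0
\]
is exact over $\BZ$ and over any field.
\end{lem}
\begin{proof}
For a single cell, $H_c^i$ is torsion-free and rationally pure of weight $i$. Suppose that this holds for $Z'$ and $Z\setminus Z'$. The connecting maps then vanish rationally by weights, and integrally because their targets are torsion-free. So it holds for $Z$. Induction on the number of cells proves the claims over $\BZ$, and we may tensor with a field because all the groups are free.
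\end{proof}

\subsection{The Koszul complex of the core}

\begin{prop}\label{prop:core}
Let $X$ be semiprojective, and let $V$ be an equivariant bundle of rank $m\ge1$ with an endomorphism $y$ of weight one. Suppose that every $K_a(X)$ is smooth and that its fixed locus has torsion-free integral cohomology. Then the complex \eqref{eq:koszul} for the core $X^c$ is exact.
\end{prop}
\begin{proof}
Consider a cell $X_F^-$, and let $w$ be the largest weight of local sections of $V|_F$. Locally on $F$, the coordinate ring of the cell has weights $\le0$, and $V$ has a homogeneous basis by the graded Nakayama lemma. So there are no sections of weight greater than $w$, and those of weight $w$ generate a subbundle of positive rank. These subbundles glue over $F$. Since $y$ raises weights, it kills this subbundle. By Lemma \ref{lem:split} the complex for $X_F^-$ is exact.

Each $K_a(X)$ is projective over $X$, hence semiprojective, and $K_a(X_F^-)$ is a union of cells of its core. Let $Z'\subset Z$ be consecutive closed initial unions in $X^c$. By Lemma \ref{lem:pure} applied to the $K_a(X)$, the complexes for $Z\setminus Z'$, $Z$ and $Z'$ form a short exact sequence. The claim follows by induction.
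\end{proof}

\subsection{Passing to a fiber}
For $B=0$ the next lemma is the known comparison for a smooth semiprojective family; see \cite[\S1.3]{HV}.

\begin{lem}\label{lem:fiber}
Let $X$ be semiprojective, $\hbar$ a function of weight one, and $\chi:X\to B$ an equivariant map to a vector space with positive weights. Suppose that every invariant affine open subset carries a vector field $\delta$ with $\delta\hbar=1$ and $\delta\chi=0$. Let $U\subset B$ be an open neighborhood of $0$ which is stable under $t\in(0,1]$. Then restriction from $X$ to $X(U)=\{\hbar=1,\ \chi\in U\}$ is an isomorphism on cohomology.
\end{lem}
\begin{proof}
On an open set $\Spec A$ as above, replace $\delta$ by its component of weight $-1$, which satisfies the same equations. It preserves the ideal $(A_{<0})$. On the quotient it is locally nilpotent and kills the functions of weight zero. So its flow acts on this part of $X_F^+$, translates $\hbar$, and preserves both $\chi$ and the projection to $F$.

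It follows that $X(U)$ is transverse to $X_F^+$. Moreover, locally over $F$, their intersection is isomorphic to $X_F^+\cap\{\hbar=0,\ \chi\in U\}$, which contracts fiberwise onto $F$. So $H^*(X_F^+)\to H^*(X_F^+\cap X(U))$ is bijective. Now compare the Gysin sequences of the two stratifications and use the five lemma.
\end{proof}

\section{Moduli spaces of parabolic $\hbar$-connections}\label{sec:moduli}

\subsection{Definitions}
A parabolic bundle of type $\Br$ is a vector bundle $E$ on $\Sigma$ with flags $0=E_{i,0}\subset E_{i,1}\subset\cdots$ in the fibers $E|_{s_i}$, whose graded pieces have dimensions $r_{i,j}$. Fix a degree $d$ and rational weights $\alpha_{i,1}>\alpha_{i,2}>\cdots>\alpha_{i,1}-1$. The slope of a bundle of type $\Br'$ and degree $d'$ is $(d'+\alpha\cdot\Br')/|\Br'|$.

We assume that $\alpha$ is \emph{generic}: no pair $(\Br',d')$ with $\Br'\le\Br$ and $0<|\Br'|<n$ has the slope of $(\Br,d)$. This forces $d$ and the $r_{i,j}$ to have no common divisor. Conversely, in that case the non-generic weights lie on a locally finite union of hyperplanes.

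\begin{thm}[Mellit {\cite[\S7]{Me}}]\label{thm:mellit}
For generic $\alpha$, consider the moduli space of stable parabolic Higgs bundles of type $\Br$ and degree $d$ whose residues vanish on the graded pieces of the flags. Its rational Betti numbers satisfy $\sum b_iu^i=u^{d_\Br}P(h_\Br)$.
\end{thm}

A parabolic \emph{$\hbar$-connection}, $\hbar\in\BC$, is a $\BC$-linear map $\nabla:E\to E\otimes\Omega^1(S)$ with $\nabla(fe)=f\nabla e+\hbar\,e\otimes df$, whose residues preserve the flags. Stability is tested on invariant subbundles, and it coincides with semistability. Stable triples $(E,\hbar,\nabla)$ of type $\Br$ and degree $d$ have a quasi-projective moduli space $Y$ \cite{Al}. The group $\BC^*$ acts on it by scaling $(\hbar,\nabla)$.

Scalar automorphisms act on $\det R\Gamma(E)$ and on the determinants of the graded pieces with weights $d+n(1-g)$ and $r_{i,j}$. Some product of powers of these lines has weight one. Twisting by its inverse gives a $\BC^*$-equivariant universal family on $Y\times\Sigma$.

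Fix $\xi_{i,j}\in\BC$ with $d+\xi\cdot\Br=0$. Let $\rho_{i,j}$ be the endomorphism of $E_{i,j}/E_{i,j-1}$ induced by $\operatorname{res}_{s_i}\nabla-\hbar\xi_{i,j}$. It has weight one. By the residue theorem the traces of the $\rho_{i,j}$ add up to zero. We obtain a map
\[
\rho:Y\to[\fl_0/L],
\]
where $\fl_0\subset\fl$ is the subspace of total trace zero.

For a pattern $R$, let $Y_R$ be the base change of $Y$ to $[(\fq_R\cap\fl_0)/Q_R]$. It is projective over $Y$. It parametrizes refinements of the flags that are preserved by the residues, such that $\rho$ vanishes on the zero blocks.

\subsection{Smoothness and limits}
The arguments in this subsection follow Inaba \cite{In} and Simpson \cite{Si}.

\begin{prop}\label{prop:smooth}
The map $(\hbar,\rho):Y\to\BA^1\times[\fl_0/L]$ is smooth of relative dimension $d_\Br+\dim L$. In particular $\hbar:Y_R\to\BA^1$ is smooth for every $R$.
\end{prop}
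\begin{proof}
Frame the graded pieces of the flags. Let $\mathcal E$ be the sheaf of endomorphisms of $E$ that preserve the flags and vanish on the graded pieces. Deformations with prescribed $\hbar$ and $\rho$ are governed by the complex
\[
\mathcal E\xrightarrow{[\nabla,\,\cdot\,]}\mathcal E\otimes\Omega^1(S).
\]
The sheaf $\mathcal E^\vee(-S)$ consists of all endomorphisms preserving the flags. By Serre duality, the second hypercohomology is dual to the space of endomorphisms of the stable object, which is $\BC$. So the trace identifies an obstruction with the corresponding obstruction for $\det E$. The latter vanishes, because a line bundle of degree $d$ carries an $\hbar$-connection with any residues that add up to $-\hbar d$.

The zeroth hypercohomology vanishes, so the first has dimension $(2g-2+k)n^2+1$. Finally, the map from $Y$ to the moduli stack given by the universal family is a $\BC^*$-torsor, which adds one to the dimension.
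\end{proof}

\begin{prop}\label{prop:semi}
Every $Y_R$ is semiprojective.
\end{prop}
\begin{proof}
It suffices to treat $Y$. Its fixed locus is closed in the zero fiber of the Hitchin map on $\{\hbar=0\}$, which is proper \cite{Yo}.

Let $(E,\hbar,\nabla)\in Y$ have slope $\mu$. For a parabolic bundle $G$ write $\deg^0G$ for its parabolic degree minus $\mu\rank G$. Consider finite decreasing filtrations of $E$ by subbundles with $\nabla G^p\subset G^{p-1}\otimes\Omega^1(S)$. If $G^p=G^{p-1}$, then $G^p$ is invariant and $\deg^0G^p\le0$. There are at most $n$ other indices, and degrees of subbundles of $E$ are bounded above. Hence $\sum_p\deg^0G^p$ is bounded above. Its denominators are bounded, so some filtration maximizes it.

Suppose that the associated graded Higgs bundle is not semistable. Its maximal destabilizing subbundle $H$ is graded, by uniqueness. Replace each $G^{p+1}$ by the preimage in $G^p$ of $H^p\subset G^p/G^{p+1}$. The new filtration is again admissible, and the sum increases by $\deg^0H>0$. This is a contradiction. So the graded Higgs bundle is stable, and the Rees construction exhibits it as the limit for $t\to0$.
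\end{proof}

\subsection{The fixed loci}

\begin{prop}\label{prop:fixed}
Every component $F$ of the fixed locus of $Y_R$ has torsion-free integral cohomology. Hence so does $Y_R$.
\end{prop}
\begin{proof}
On $F$ we have $\hbar=0$. The universal bundle on $F\times\Sigma$ and its refined flags are graded by $\BC^*$, and the Higgs field $\theta$ has degree one. For points $(E,\theta)$ and $(E',\theta')$ of $F$, let $\CH$ be the sheaf of maps $E\to E'$ preserving the refined flags. Let $\CH^R\subset\CH$ consist of the maps that vanish on the zero blocks. With subscripts denoting degrees, consider the complex
\[
\mathcal C:\quad\CH_0\to\CH^R_1\otimes\Omega^1(S),\qquad f\mapsto\theta'f-f\theta.
\]

A nonzero map between stable Higgs bundles of equal slope is an isomorphism. So $H^0(\Sigma,\mathcal C)$ is a line if the two points coincide and is zero otherwise. By Serre duality, $H^2(\Sigma,\mathcal C)^*$ consists of maps of parabolic Higgs bundles $E'\to E$ of degree $-1$. Such a map cannot be an isomorphism, because $E$ and $E'$ have the same rank in each degree. So $H^2(\Sigma,\mathcal C)=0$. When the points coincide, $H^1(\Sigma,\mathcal C)$ is the invariant part of the tangent space to $Y_R$, so it has dimension $m=\dim F$.

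Thus the direct image of $\mathcal C$ on $F\times F$ is represented by a map of vector bundles $\phi:A^0\to A^1$ with $\rank A^1-\rank A^0=m-1$. Over its degeneracy scheme the kernel of $\phi$ is a line subbundle. A local generator of this kernel is an isomorphism between the two families. Since the moduli space is fine, the degeneracy scheme is the reduced diagonal. It has the expected codimension, so the Porteous formula \cite[Theorem 14.4]{Fu} gives its class as $c_m(A^1-A^0)$.

The terms of $\mathcal C$ differ from sheaves of all homomorphisms of a given degree by sheaves supported over $S$, which are filtered by homomorphisms between graded pieces of the flags. Hence the $K$-theory class of $\mathcal C$ on $F\times F\times\Sigma$ is a sum of products of classes from the two copies of $F\times\Sigma$. In topological $K$-theory we have $K^*(F\times\Sigma)=K^*(F)\otimes K^*(\Sigma)$, because $K^*(\Sigma)$ is free. Integrating over $\Sigma$, we find that $A^1-A^0$ is a sum of classes $a\boxtimes b$, where $a$ and $b$ both lie in $K^0(F)$ or both lie in $K^1(F)$.

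Such a class is pulled back, by a product map, from a product of two Grassmannians or of two unitary groups. These spaces have free cohomology. So the Chern classes of $a\boxtimes b$ lie in the image of $H^*(F,\BZ)\otimes H^*(F,\BZ)$. By the Whitney formula the class of the diagonal is $\sum a_i\boxtimes b_i$ with $a_i,b_i\in H^*(F,\BZ)$. Then every homogeneous class $x$ satisfies
\[
x=\sum_i\pm\Big(\int_Fxa_i\Big)b_i,
\]
and the right side vanishes if $x$ is torsion. The claim for $Y_R$ follows from \eqref{eq:core} and Lemma \ref{lem:pure}.
\end{proof}

\section{From $\hbar$-connections to character varieties}\label{sec:final}

\subsection{Coefficients in a perverse sheaf}
Keep the data $\Br,d,\alpha,\xi$ of Section \ref{sec:moduli}. Let $Z\subset Y$ be the locus where $\rho$ is nilpotent, and let $Z^1=Z\cap\{\hbar=1\}$. Functions of positive weight vanish on the core, so $Y^c\subset Z\cap\{\hbar=0\}$.

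\begin{thm}\label{thm:sheaves}
Let $\Bk$ be any field. For every $\Delta$-filtered $\CP\in\Perv$ the restriction maps
\begin{equation}\label{eq:restrict}
H^*(Z^1,\rho^*\CP)\leftarrow H^*(Z,\rho^*\CP)\to H^*(Y^c,\rho^*\CP)
\end{equation}
are bijective. In each degree these functors are exact on $\Delta$-filtered objects, and
\begin{equation}\label{eq:formula}
\sum_j\dim H^j(Z^1,\rho^*\CP)\,u^j=u^{d_\Br}P(\ch\CP).
\end{equation}
\end{thm}
\begin{proof}
Let $R$ be a zero pattern, so that $Y_R$ maps into $Z$. By proper base change, the maps \eqref{eq:restrict} for $\CS_R$ are, up to a shift, the restrictions from $Y_R$ to $\{\hbar=1\}$ and to $Y_R^c$. They are bijective by Lemma \ref{lem:fiber} with $B=0$ and by \eqref{eq:core}. So the maps are bijective for tilting objects, and then for $\CP$ by \eqref{eq:tilt} and the five lemma.

Put $\Phi^j(\CP)=H^j(Y^c,\rho^*\CP)$ for all $\CP\in\Perv$. For every pattern $R$ the preimage of $Y^c$ in $Y_R$ is $Y_R^c$, so
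\[
\Phi^j(\CS_R)=H^{j+\dim\CN_R}(Y_R^c).
\]
A free block of $R$ defines an equivariant bundle on $Y_R$ with an endomorphism of weight one, and $K_a(Y_R)=Y_{R_a}$. Since $\partial$ commutes with base change, $\Phi^*$ turns \eqref{eq:sheafkoszul} into the complex \eqref{eq:koszul} for $Y_R^c$. That complex is exact by Proposition \ref{prop:core}, whose hypotheses are Propositions \ref{prop:smooth}, \ref{prop:semi} and \ref{prop:fixed}. Proposition \ref{prop:criterion} now gives exactness on $\Delta$-filtered objects.

Consequently both sides of \eqref{eq:formula} depend linearly on the class of $\CP$ in $K_0(\Perv)$. It remains to check the formula for $\CS_R$ with $R$ a zero pattern. By Proposition \ref{prop:fixed} the Betti numbers of $Y_R^c$ do not depend on $\Bk$. They are also the Betti numbers of $Y_R\cap\{\hbar=0\}$, which is semiprojective with the same core. This is the moduli space of Theorem \ref{thm:mellit} for the refined type $\Br_R$, because a small perturbation of $\alpha$ separating the weights of the blocks is generic and does not change stability. Finally, $d_{\Br_R}=d_\Br+\dim\CN_R$ and $h_{\Br_R}=\ch\CS_R$.
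\end{proof}

\subsection{Generic eigenvalues}
Given the classes $C_i$, choose $\xi_{i,j}$ with
\[
\exp(-2\pi\sqrt{-1}\,\xi_{i,j})=v_{i,j},\qquad0\le\operatorname{Re}\xi_{i,j}<1.
\]
Take $\epsilon>0$ so small that, for each $i$, the $\epsilon$-discs around the $\xi_{i,j}$ are disjoint and this exponential is injective on their union.

We use Deligne's Riemann--Hilbert correspondence \cite[II.5]{De}. It is an equivalence, valid in holomorphic families, between logarithmic connections whose residues have eigenvalues in these discs and local systems whose local monodromies have eigenvalues in their images. The local monodromy is conjugate to the exponential of the residue. Such a connection has unique invariant flags for which the eigenvalues on the $j$-th graded piece lie in the $j$-th disc.

\begin{thm}\label{thm:main}
Let $g\ge0$, and let $C_1,\ldots,C_k\subset\GL_n$ be generic conjugacy classes of arbitrary Jordan type $\lambda$. Then $IH^*(\CM,\BZ)$ is a free abelian group, and
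\[
\sum_i\rank IH^i(\CM,\BZ)\,u^i=u^DP(s_{\lambda'}).
\]
\end{thm}
\begin{proof}
The number $d=-\xi\cdot\Br$ is an integer because $v^\Br=1$. A common divisor $m>1$ of $d$ and the $r_{i,j}$ would give $v^{\Br/m}=1$, contrary to genericity. So generic weights $\alpha$ exist. All local systems with the given eigenvalues are irreducible, so the corresponding connections are stable. Hence $\CM$ is analytically isomorphic to $\rho^{-1}(\overline O_\lambda)\subset Z^1$.

By Proposition \ref{prop:smooth}, the map $\CM\to[\overline O_\lambda/L]$ is smooth, and $\CM$ is empty or has pure dimension $d_\Br+\dim O_\lambda=D$. Therefore $IH^*(\CM,\BZ)$ is the cohomology of
\[
R\Gamma\big(Z^1,\rho^*\IC(\overline O_\lambda,\BZ)\big)[-\dim O_\lambda],
\]
and it is finitely generated. Tensor this complex with a field $\Bk$. By Proposition \ref{prop:satake}(1) and Theorem \ref{thm:sheaves}, the result has Poincar\'e polynomial $u^DP(s_{\lambda'})$. This does not depend on $\Bk$, so the universal coefficient theorem excludes torsion.
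\end{proof}

\begin{cor}\label{cor:ordinary}
Suppose that the classes are generic and each $\lambda^{i,j}$ is a single row or a single column; for instance, each $C_i$ is regular or semisimple. Then $H^*(\CM,\BZ)$ is free, and $\CM$ has Poincar\'e polynomial $u^DP(s_{\lambda'})$ over every field.
\end{cor}
\begin{proof}
Let $R$ have one block for each $r_{i,j}$, free for rows and zero for columns. By Proposition \ref{prop:satake}, $\Delta_\lambda=\CS_R$, which is the shifted constant sheaf on $\overline O_\lambda$. Now argue as above.
\end{proof}

\begin{rem}\label{rem:sharp}
Two classical examples show the limits of Theorem \ref{thm:main}.

Take $g=0$, $n=2$, and let $C_1=C_2=C_3=-C_4$ be the regular unipotent class. This tuple is generic. The variety $\CM$ is the Cayley cubic $x^2+y^2+z^2+xyz=4$, the quotient of $(\BC^*)^2$ by inversion. The locus where the monodromies lie in the $C_i$ themselves is the complement of the four nodes. Its fundamental group is $\BZ^2\rtimes\BZ/2$, so its first homology is $(\BZ/2)^3$. By duality $IH_c^3(\CM,\BZ)=(\BZ/2)^3$ as well.

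Next take $g\ge3$, $n=2$, $k=1$ and $C_1=\{1\}$, which is not generic. The reducible representations have codimension $4g-6$ in $\CM$, so $IH^3(\CM,\BZ)$ is $H^3$ of the irreducible locus. It contains the well-known obstruction to a universal bundle, pulled back from $H^3(B\PGL_2,\BZ)=\BZ/2$. To see that this class is nonzero, restrict to $B_l=1$ and $A_l\in\SL_2$. The reducible tuples have complex codimension $g-1\ge2$ in $\SL_2^g$, so the irreducible ones form a $2$-connected space. The map from its quotient to $B\PGL_2$ is therefore injective on $H^3$.
\end{rem}

\subsection{Arbitrary eigenvalues}
Now drop genericity, and suppose that each $\lambda^{i,j}$ is a single row or a single column. Call $(i,j)$ free if $\lambda^{i,j}$ is a row, which includes the case $r_{i,j}=1$, and zero otherwise. For a type $\Br'\le\Br$ put
\[
f_{\Br'}=\prod_{\text{free}}e_{r'_{i,j}}[X_i]\prod_{\text{zero}}h_{r'_{i,j}}[X_i].
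\]

\begin{thm}\label{thm:nongeneric}
Suppose that $C_1$ has $n$ distinct eigenvalues and that each $\lambda^{i,j}$ is a row or a column. Then $H^*_{\GL_n}(\CR,\BZ)$ is free, and
\[
\sum_i\rank H^i_{\GL_n}(\CR,\BZ)\,u^i=u^{D-2}\sum_{\{\Br^1,\ldots,\Br^m\}}\ \prod_{a=1}^m\frac{u^2P(f_{\Br^a})}{1-u^2}.
\]
The sum runs over the unordered decompositions $\Br=\Br^1+\cdots+\Br^m$, $m\ge1$, into nonzero types with $v^{\Br^a}=1$.
\end{thm}
\begin{proof}
It suffices to prove the formula over an arbitrary field. We let the free eigenvalues vary to obtain a smooth space, apply the method of Atiyah and Bott \cite{AB} to it, and then return to the special fiber.

\emph{Step 1: a smooth family.}
Let $\widetilde C_i$ parametrize decompositions of $\BC^n$ into subspaces of dimensions $r_{i,j}$, together with an invertible matrix preserving them. We require that the matrix is the scalar $v_{i,j}$ on each summand marked zero, and that different summands share no eigenvalue. This is a smooth affine variety.

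Let $T\subset\GL_n$ be the diagonal torus. Let $\CX=\CX(\Br)$ be the affine variety of solutions of the equation defining $\CR$, with $M_1\in T$ regular and $M_i\in\widetilde C_i$ for $i\ge2$. It is smooth, because
\begin{equation}\label{eq:etale}
\GL_n\times^T\CX\to\GL_n^{2g}\times\widetilde C_2\times\cdots\times\widetilde C_k
\end{equation}
is \'etale. A subscript $\epsilon$ will denote the open subset where the eigenvalues on each summand lie in the image of its $\epsilon$-disc. A subscript $0$ will denote the closed subset where they equal $v_{i,j}$. Thus $H^*_{\GL_n}(\CR)=H_T^*(\CX_0)$.

Shrink $\epsilon$ so that $kn\epsilon$ is less than every nonzero number $|d'+\xi\cdot\Br'|$ with $d'\in\BZ$ and $\Br'\le\Br$. By the residue theorem, a connection of type $\Br'$ with eigenvalues in the discs then has degree exactly $-\xi\cdot\Br'$. In particular $v^{\Br'}=1$ whenever such a connection exists.

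Choose integers $\vartheta_1,\ldots,\vartheta_n$ whose averages over distinct nonempty subsets are distinct. Every subrepresentation of a point of $\CX$ is a coordinate subspace, and we define its slope to be the corresponding average. Semistability and stability then coincide. For $\Br'\le\Br$ let $N(\Br')$ be the quotient of the stable locus $\CX^s(\Br')$ by the diagonal torus. It is projective over the affine quotient of $\CX(\Br')$ \cite{Ki}.

\emph{Step 2: the stable loci.}
Put
\[
c(\Br',\Br'')=(2g-2+k)|\Br'||\Br''|-\sum_{\text{zero}}r'_{i,j}r''_{i,j},\qquad D(\Br')=c(\Br',\Br')+2-\sum_{\text{free}}r'_{i,j},
\]
so that $D(\Br)=D$. If $v^{\Br'}\ne1$, then $N(\Br')_\epsilon$ is empty. If $v^{\Br'}=1$, we claim that
\begin{equation}\label{eq:stable}
H^*(N(\Br')_\epsilon)\xrightarrow{\ \sim\ }H^*(N(\Br')_0),
\end{equation}
and that both sides have Poincar\'e polynomial $u^{D(\Br')}P(f_{\Br'})$.

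Take the type $\Br'$ and the degree $-\xi\cdot\Br'$. Start with the weights $\operatorname{Re}\xi_{i,j}$ and add a small positive multiple of $\vartheta$ at $s_1$. Then make a much smaller perturbation to obtain distinct, rational, generic weights $\alpha$. This is possible because some $r'_{1,j}$ equals $1$. Order the flags by decreasing weight. By the formula for degrees in Step 1, $\alpha$-stability of a connection with eigenvalues in the discs is $\vartheta$-stability of its monodromy.

Let $R$ be the pattern with one block for each nonzero $r'_{i,j}$, marked as $(i,j)$ is. Let $\chi$ record the characteristic polynomials of $\rho$ on the free blocks, and let $U$ be the set where all their roots have modulus less than $\epsilon$. The Riemann--Hilbert correspondence gives
\[
N(\Br')_\epsilon=Y_R(U),\qquad N(\Br')_0=Y_R\cap Z^1.
\]
Over an affine open subset of $Y_R$, the $L$-torsor of framings is affine, and it is smooth over $\BA^1\times(\fq_R\cap\fl_0)$. Lift the vector field $d/d\hbar$ to it and take the $L$-invariant component. This descends to a vector field as required in Lemma \ref{lem:fiber}. So $H^*(Y_R)\to H^*(Y_R(U))$ is bijective. The map $H^*(Y_R)\to H^*(Y_R\cap Z^1)$ is bijective too, by \eqref{eq:core} and by \eqref{eq:restrict} for $\CS_R$. This proves \eqref{eq:stable}. The Poincar\'e polynomial is given by \eqref{eq:formula} and \eqref{eq:dim}.

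\emph{Step 3: the stratification.}
Stratify $\CX$ by the types $\tau=(\Br^1,\ldots,\Br^m)$ of the Harder--Narasimhan factors \cite{Ho}. The strata $S_\tau$ can be ordered so that initial unions are open. By the choice of $\vartheta$, each unordered decomposition of $\Br$ gives exactly one $\tau$.

Let $F_\tau\subset S_\tau$ consist of the block diagonal tuples. It is open in the fixed locus of the torus $T_\tau=(\BC^*)^m$ of block scalar matrices. The stratum $S_\tau$ is its attracting set for a cocharacter of $T_\tau$, and hence a smooth affine space bundle over $F_\tau$. A complement to $T_\tau$ in $T$ acts freely on $F_\tau$, so
\[
H_T^*(S_{\tau,\epsilon})=H^*\Big(\prod_aN(\Br^a)_\epsilon\Big)[x_1,\ldots,x_m],\qquad\deg x_a=2.
\]

By \eqref{eq:etale}, for $a\neq b$ the character $x_b-x_a$ of $T_\tau$ occurs in the tangent space of $\CX$ at a point of $F_\tau$ with multiplicity $c(\Br^a,\Br^b)$. The normal space to $S_\tau$ is the sum of these weight spaces for $a<b$. Modulo classes of positive degree on $\prod N(\Br^a)_\epsilon$, its Euler class is $\prod_{a<b}(x_b-x_a)^{c(\Br^a,\Br^b)}$. So the Euler class is not a zero divisor over any field, and the Gysin sequences break into short exact sequences. The Poincar\'e series of $H_T^*(\CX_\epsilon)$ is therefore
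\[
\sum_\tau u^{2\sum_{a<b}c(\Br^a,\Br^b)}\prod_a\frac{u^{D(\Br^a)}P(f_{\Br^a})}{1-u^2},
\]
summed over those $\tau$ with all $v^{\Br^a}=1$. This is the asserted series, because
\[
D-2=\sum_a\big(D(\Br^a)-2\big)+2\sum_{a<b}c(\Br^a,\Br^b).
\]

\emph{Step 4: the special fiber.}
Let $\kappa:\CX\to\CX\git T$ be the quotient map. Let $W$ run over the open neighborhoods of $\kappa(\CX_0)$ in $\kappa(\CX_\epsilon)$. The Kempf--Ness set of $\CX$ is proper over $\CX\git T$. Moreover $\CX$ deformation retracts onto it along the fibers of $\kappa$, equivariantly for the compact torus \cite{Sch}. Hence
\[
\varinjlim_WH_T^*(\kappa^{-1}W)=H_T^*(\CX_0).
\]
The projection $S_\tau\to F_\tau$ commutes with $\kappa$, and $F_\tau/T$ is proper over $\CX\git T$. Hence
\[
\varinjlim_WH_T^*(S_\tau\cap\kappa^{-1}W)=H_T^*(F_{\tau,0}).
\]
By \eqref{eq:stable}, restriction from $H_T^*(S_{\tau,\epsilon})$ to this limit is bijective. Compare the Gysin sequences of $\CX_\epsilon$ with the direct limit of those of $\kappa^{-1}W$. The five lemma gives $H_T^*(\CX_\epsilon)\cong H_T^*(\CX_0)$.
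\end{proof}

For example, take $g=0$, $n=2$ and three regular semisimple classes for which $\Br$ has exactly one proper decomposition as in the theorem. The formula gives
\[
\frac1{1-u^2}+\frac{u^2}{(1-u^2)^2}=\frac1{(1-u^2)^2}.
\]
This agrees with a direct computation, since $\CX_0$ is the union of two lines meeting at a $T$-fixed point.

\end{document}
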